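# A universal dimension bound for hyperbolic reflection groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vinberg and Prokhorov proved that hyperbolic reflection groups of finite covolume exist only in bounded dimension. We show that the volume hypothesis can be removed once dimension is measured intrinsically. The limit set of a finitely generated discrete reflection group in $\mathbb H^n$ has topological dimension at most $345$, whatever $n$ is. If the group is convex cocompact, its virtual cohomological dimension is at most $346$. For right-angled groups we obtain the sharp bound $7$ for the limit set. We also show that the quotient of any lattice in $\operatorname{Isom}\mathbb H^n$ by its reflection subgroup has virtual cohomological dimension at least $n-346$.

## 1. Introduction

A *reflection group* is a discrete group $W<\operatorname{Isom}\mathbb H^n$ generated by reflections in hyperplanes. Its fundamental chamber $P$ is a Coxeter polyhedron, which has finitely many facets exactly when $W$ is finitely generated. We write $\Lambda(W)$ for the limit set, $\dim$ for covering dimension, and $\operatorname{vcd}$ for virtual cohomological dimension.

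### Known results

Vinberg [19] proved that $n\le 29$ if $P$ is compact. Prokhorov [18], using an inequality of Khovanskii, proved that $n\le 995$ if $P$ has finite volume. Burcroff [5] and Alexandrov [1] improved the compact bound under combinatorial hypotheses.

Recent computer-assisted preprints give $n\le81$ in finite volume (Guo and Zheng [11]), and then $n\le57$ in finite volume and $n\le17$ in the compact case (Kolpakov [15]). The largest known examples have $n=8$ in the compact case (Bugaenko [4]) and $n=21$ in finite volume (Borcherds [2]). For right-angled polyhedra of finite volume, Kolpakov [14] improved Dufour's bound $12$ [10] to $8$, which is attained by an example of Potyagailo and Vinberg [17].

All these results concern groups whose limit set is the whole sphere. Reflection groups of infinite covolume exist in every $\mathbb H^n$, and large $n$ gives room for new constructions, such as the convex cocompact groups with three-dimensional limit sets of Douba, Lee, Marquis and Ruffoni [8].

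Moussong conjectured that word-hyperbolic Coxeter groups have bounded vcd. Januszkiewicz and Świątkowski [13] disproved this, even for right-angled groups, although they did prove a bound for virtual Poincaré duality groups. To my knowledge, no bound independent of $n$ was known for reflection groups of infinite covolume in $\mathbb H^n$, even for right-angled convex cocompact ones.

### New results

**Theorem A.** *Let $W$ be a finitely generated reflection group in $\mathbb H^n$, with $n$ arbitrary. Let $r$ be the largest rank of a free abelian subgroup of $W$. Then*
$$\dim\Lambda(W)\le 345,\qquad \operatorname{vcd}W\le\max(346,r).$$
*In particular, $\operatorname{vcd}W\le346$ if $W$ is word-hyperbolic, for instance convex cocompact.*

So Moussong's conjecture is true for reflection groups of real hyperbolic spaces. The groups of [13] with large vcd are not reflection groups in any $\mathbb H^n$.

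The term $r$ is needed because of affine Weyl groups. Finite generation is needed because the reflection subgroup of $O^+(n,1;\mathbb Z)$ is normal, and so has limit set $S^{n-1}$.

**Theorem B.** *If $W$ is moreover right-angled, then $\dim\Lambda(W)\le7$, and this is sharp. If $W$ is right-angled and convex cocompact, then $\dim\Lambda(W)\le4$ and $\operatorname{vcd}W\le5$.*

The theorems of Vinberg and Prokhorov say that in high dimension the reflections in a lattice generate a subgroup of infinite index. In fact the quotient retains all but a bounded part of the dimension.

**Theorem C.** *Let $\Gamma<\operatorname{Isom}\mathbb H^n$ be a lattice, and let $W$ be the subgroup generated by its reflections. Then $\operatorname{vcd}(\Gamma/W)\ge n-346$.*

Every word-hyperbolic right-angled Coxeter group is a reflection group in some $O(p,q)$ [6]. The last theorem shows that $q$ must grow with the vcd.

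**Theorem D.** *Let $W$ be a Coxeter group of finite rank with no connected affine subdiagram on three or more nodes, for instance a word-hyperbolic one. Let $G$ be a symmetric matrix with $G_{aa}=1$, with $G_{ab}=-\cos(\pi/m_{ab})$ if $m_{ab}<\infty$, and with $G_{ab}<-1$ if $m_{ab}=\infty$. If $G$ has at most $q$ negative eigenvalues, where $q\ge1$, then $\operatorname{vcd}W\le Cq\log(q+1)$ for an absolute constant $C$.*

The constant $346$ is not optimized. For polytopes of finite volume, Theorem A gives $n\le346$, which reproves Prokhorov's theorem but does not improve the numbers in [11, 15]. What is new is that no hypothesis on the volume is needed.

### Method

We use no face counting and no computer. Starting from a nonzero cohomology class of a nerve, we examine the walls one at a time, farthest from a base point first. Each wall is either deleted or replaced by its link, so that nonzero cohomology survives. After $56$ links, the Lorentzian signature forces the remaining diagram to have bounded degree. Only boundedly many further links are then possible.

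Choosing a farthest facet goes back to Nikulin [16], and Kolpakov [14] iterates this choice for right-angled polytopes. Lemma 4 is a cohomological form of that idea which needs neither right angles nor finite volume. Lemma 1(b) is the observation of Vinberg that also drives [5, §9]. The deletion–link sequence is standard in combinatorial topology.

## 2. Diagrams

We realize $\mathbb H^n$ as the future sheet of $\langle x,x\rangle=-1$ in $\mathbb R^{n,1}$. Let $V$ be the set of inward unit normals to the facets of $P$, so that
$$P=\{x\in\mathbb H^n:\langle x,a\rangle\ge0\text{ for all }a\in V\}.$$
For distinct $a,b\in V$, the product $\langle a,b\rangle$ either equals $-\cos(\pi/m)$ for an integer $m\ge2$ or is at most $-1$ [20].

Fix an interior point $o$ of $P$. The *height* of a vector $z$ is $s(z)=\langle o,z\rangle$. Every $a\in V$ has positive height, and the form is positive definite on $\ker s$.

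Elements of $V$ are called *nodes*. Distinct nodes are *adjacent* if their product is nonzero, in which case it is at most $-\frac12$. Subsets of $V$ carry the induced graph structure. For $H\subset V$, let $\partial H$ be the set of nodes outside $H$ with a neighbour in $H$. We write $T+b$ and $B-b$ for adding and removing a node.

A finite set of nodes is:

- *elliptic* if its Gram matrix is positive definite;
- *semidefinite* if its Gram matrix is positive semidefinite;
- *singular* if it is semidefinite but not elliptic;
- *indefinite* if it is not semidefinite.

We use two classical classifications [12, §§2.4–2.7, 6.8–6.9].

**(C1)** The components of a semidefinite set are finite or affine Coxeter diagrams. Each is a cycle, or a tree obtained from a path by adding at most two nodes. Hence in a semidefinite set every node has at most $4$ neighbours, and a ball of radius $\rho$ has at most $2\rho+3$ nodes. In an elliptic set, a node $b$ has at most $3$ neighbours, and $\sum_{a\ne b}|\langle a,b\rangle|\le\frac32$.

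**(C2)** A minimal indefinite set is connected, has at most $10$ nodes, and has diameter at most $8$. Indeed, it is either a pair with product less than $-1$ or the diagram of a hyperbolic Coxeter simplex of finite volume. These diagrams have at most $10$ nodes, and the three with $10$ nodes are not paths.

**Lemma 1.** *Let $H\subset V$ be finite and not elliptic.*

*(a) Some nonnegative combination $z\neq0$ of $H$ has $\langle z,z\rangle\le0$.*

*(b) Every indefinite set meets $H\cup\partial H$.*

*(c) If $H$ is singular, then $z$ is null, and a finite set containing $H$ is semidefinite if and only if it lies in $V_z=V\cap z^\perp$.*

*Proof.* (a) Take a nontrivial combination of nonpositive square, and replace its coefficients by their absolute values. This does not increase the square. The resulting vector has positive height, so it is nonzero.

(b) The form is semidefinite on $z^\perp$, which contains every node outside $H\cup\partial H$.

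(c) If $J\supset H$ is semidefinite, then $z$ is an isotropic vector in the semidefinite space spanned by $J$. So $z\perp J$. The converse holds because $z^\perp$ is semidefinite. ∎

Let $L\subset K$ be the simplicial complexes of elliptic sets and of semidefinite sets. For $A\subset V$, let $L_A$ and $K_A$ be the induced subcomplexes. Coefficients are in $\mathbb Z$, and $\tilde H^{-1}(\{\emptyset\})=\mathbb Z$. Theorems A–C will follow from the next statement.

**Theorem 2.** *For every finite $A\subset V$ and every $k\ge D$ we have $\tilde H^k(K_A)=0$, where:*

1. *$D=346$ in general;*
2. *$D=8$ if $P$ is right-angled;*
3. *$D=5$ if $P$ is right-angled and there are no singular sets.*

## 3. Proof of Theorem 2

Suppose that $\tilde H^{d-1}(K_A)\ne0$. We must show that $d\le D$.

### 3.1. Testing nodes

For disjoint sets $T,B\subset A$ with $T$ semidefinite, put
$$K(T,B)=\{J\subset B: T\cup J\text{ is semidefinite}\}.$$
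Call $(T,B)$ a *state* if $\tilde H^{d-1-|T|}(K(T,B))\neq0$. Thus $(\emptyset,A)$ is a state.

**Lemma 3.** *Let $(T,B)$ be a state.*

*(a) For each $b\in B$, at least one of $(T,B-b)$ and $(T+b,B-b)$ is a state.*

*(b) If $T\cup B$ is semidefinite, then $B=\emptyset$ and $|T|=d$.*

*Proof.* (a) If $T+b$ is indefinite, then $K(T,B)=K(T,B-b)$. Otherwise $K(T+b,B-b)$ is the link of $b$ in $K(T,B)$. The cohomology sequence of the pair then gives an exact sequence
$$\tilde H^{k-1}(K(T+b,B-b))\to\tilde H^k(K(T,B))\to\tilde H^k(K(T,B-b)).\tag{1}$$

(b) Here $K(T,B)$ is the full simplex on $B$. It has nonzero reduced cohomology only if $B=\emptyset$, and then only in degree $-1$. ∎

To *test* $b$ means to pass to $(T,B-b)$ if this is a state, and to $(T+b,B-b)$ otherwise. We say that $b$ is *discarded* or *accepted*, respectively. We choose the order of the tests but not their outcomes.

### 3.2. Testing the highest nodes

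**Lemma 4.** *Let $1\le j\le d-2$. There is a state $(T,B)$ with $|T|=j$ that has the following properties.*

*(a) $T+b$ is elliptic for every $b\in B$.*

*(b) If $z=\sum_{b\in B}m_b\,b$ with all $m_b\ge0$ and $M=\sum m_b>0$, then $\langle z,z\rangle>-4M^2/j$.*

*(c) If $P$ is right-angled, then $K(T,B)=K_B$, and (b) improves to $\langle z,z\rangle>-M^2/j$.*

*Proof.* Start from $(\emptyset,A)$ and repeatedly test a highest node of $B$, until $|T|=j$. By Lemma 3(b), the set $B$ is not exhausted earlier. Now $s(b)\le s(a)$ for all $b\in B$ and $a\in T$.

Next test every $b\in B$ for which $T+b$ is not elliptic. All these nodes are discarded. This is clear if $T+b$ is indefinite. If $T+b$ is singular, then $K(T+b,B-b)$ is a full simplex, possibly empty, by Lemma 1(c). It therefore has no reduced cohomology in degree $d-2-j\ge0$. This proves (a). Since $B$ is still nonempty, $T$ is elliptic.

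For (b), put $t=\sum_{a\in T}a$ and $\theta=s(z)/s(t)$. The ordering of heights gives $0<\theta\le M/j$. We also have $0<\langle t,t\rangle\le j$, and $\langle z,t\rangle\ge-\frac32M$ by (a) and (C1).

If $z=\theta t$, then $\langle z,z\rangle>0$ and there is nothing to prove. Otherwise $z-\theta t$ is a nonzero vector of height zero, so
$$0<\langle z-\theta t,z-\theta t\rangle\le\langle z,z\rangle+3\theta M+\theta^2j\le\langle z,z\rangle+\frac{4M^2}{j}.$$

If $P$ is right-angled, then (a) implies $B\perp T$. Hence $K(T,B)=K_B$, and the term $3\theta M$ disappears. ∎

### 3.3. The right-angled cases

Here adjacent nodes have product at most $-1$.

*Proof of Theorem 2(2).* Suppose $d\ge9$, and apply Lemma 4 with $j=d-2\ge7$. Then $\tilde H^1(K_B)\ne0$.

If $c\in B$ had two neighbours $b,b'\in B$, then $z=3c+2b+2b'$ would satisfy
$$\langle z,z\rangle\le17-24=-7=-M^2/7,$$
contrary to Lemma 4(c). So $B$ is a disjoint union of edges and isolated nodes. By Lemma 1(b), at most one of these edges is indefinite. Thus $K_B$ is a simplex, or the join of $S^0$ with a possibly empty simplex. In either case $\tilde H^1(K_B)=0$, a contradiction. ∎

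*Proof of Theorem 2(3).* Every edge is now indefinite, so $K$ is the complex of independent sets of the diagram. By Lemma 1(b), any two disjoint edges are joined by an edge.

Suppose $d\ge6$, and apply Lemma 4 with $j=d-3\ge3$. Then $\tilde H^2(K_B)\ne0$. The set $B$ contains no triangle, since the sum of its three nodes would have square at most $-3=-M^2/3$.

Choose a minimal $B_1\subset B$ with $\tilde H^2(K_{B_1})\ne0$. It contains an edge $uv$. Let $B_2$ be the set of nodes of $B_1-v$ not adjacent to $v$. By (1) and minimality, $\tilde H^1(K_{B_2})\neq0$.

The neighbours of $u$ in $B_2$ are independent, because there are no triangles. The remaining nodes of $B_2$ are also independent, because an edge between them would not be joined to $uv$. So $B_2$ is bipartite.

Choose a minimal $B_3\subset B_2$ with $\tilde H^1(K_{B_3})\ne0$, and let $Y,Y'$ be its two parts. The neighbourhoods in $Y'$ of the nodes of $Y$ are totally ordered by inclusion, since otherwise there would be two disjoint edges not joined by an edge. Take $y\in Y$ with the largest neighbourhood. Its non-neighbours in $B_3$ are independent, so its link in $K_{B_3}$ is a possibly empty simplex. By (1), $\tilde H^1(K_{B_3-y})\ne0$, contradicting minimality. ∎

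### 3.4. Localization

**Lemma 5.** *Let $(T,B)$ be a state. Let $H$ be a set of nodes such that every minimal indefinite subset of $T\cup B$ meets $H\cup\partial H$. Then there is a semidefinite set $S$ such that:*

- *$T\subset S\subset T\cup B$ and $|S|=d$;*
- *every node of $S\setminus(T\cup H)$ is within distance $8$, in the graph $S$, of a node of $S\cap\partial H$.*

By Lemma 1(b), the hypothesis holds for every non-elliptic $H$.

*Proof.* First test all nodes of $B$ that lie in $H\cup\partial H$. Then, for as long as possible, test a remaining node $b$ with the following property: $b$ is the end of a path of length at most $8$ that starts in $\partial H$ and has all its other nodes in the current set $T$.

Let $(S,B')$ be the final state. The distance assertion holds by construction.

Suppose that $S\cup B'$ contains a minimal indefinite set $H'$. Then $H'$ meets $H\cup\partial H$. It also meets $B'$, because $S$ is semidefinite. Since $H'$ is connected and $B'$ is disjoint from $H\cup\partial H$, the set $H'$ meets $\partial H$. A shortest path in $H'$ from $\partial H$ to $B'$ has length at most $8$ by (C2), and all its nodes except the last lie in $S$. So another test was possible, a contradiction.

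Hence $S\cup B'$ is semidefinite, and $|S|=d$ by Lemma 3(b). ∎

### 3.5. The general case

*Proof of Theorem 2(1).* We may assume $d\ge58$. Take the state $(T,B)$ of Lemma 4 with $j=56$, and put $U=T\cup B$.

Suppose $c\in B$ has ten neighbours $b_1,\dots,b_{10}\in B$. Then $z=12c+3\sum b_i$ has $M=42$ and
$$\langle z,z\rangle\le144+90-360=-126=-4M^2/56,$$
contrary to Lemma 4(b). So a node of $B$ has at most $9$ neighbours in $B$. It has at most $3$ neighbours in $T$, by Lemma 4(a). Applying (C1) to the nodes of $T$, we obtain:

$(*)$ *If $S$ is semidefinite and $T\subset S\subset U$, then every node of $U$ has at most $12$ neighbours in $S$.*

By (C1), balls of radius $8$ and $9$ in such a set $S$ have at most $19$ and $21$ nodes.

Call a node $c$ together with four of its neighbours $a_1,\dots,a_4$ a *star*. A star is not elliptic, since $2c+\sum a_i$ has square at most $4+4-8=0$.

**Case 1: $U$ contains no star.** By Lemma 3(b), $U$ contains a minimal indefinite set $H$. This set is connected and all degrees in $U$ are at most $3$, so
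$$|U\cap\partial H|\le3|H|-2(|H|-1)\le12.$$
Lemma 5 gives $d\le56+10+12\cdot19=294$.

**Case 2: $U$ contains a star $H$.** Test all nodes of $B$ in $H\cup\partial H$, and call the resulting state $(T',B')$. By $(*)$,
$$|T'|\le56+5+5\cdot12=121.$$

*Case 2a: every node of $H$ has at most three neighbours in $T'$.* Apply Lemma 5 to $(T',B')$ and $H$. The set $S\cap\partial H=T'\cap\partial H$ has at most $15$ nodes, and it contains $T'\setminus(T\cup H)$. So every node of $S\setminus(T\cup H)$ is within distance $8$ of one of these nodes. Hence
$$d\le56+5+15\cdot19=346.$$

*Case 2b: some $h\in H$ has four neighbours $a_1,\dots,a_4\in T'$.* Apply Lemma 5 to $(T',B')$ and the star $H'=\{h,a_1,\dots,a_4\}$. Neither $h$ nor any of its neighbours lies in $B'$.

A node of $S\cap\partial H'$ is either adjacent to some $a_i$ or is one of the other neighbours of $h$ in $S$. By $(*)$ there are at most eight of the latter. So $S\setminus T'$ is covered by four balls of radius $9$ and at most eight balls of radius $8$, all centred in $T'$. Omitting the centres from the count,
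$$d\le121+4\cdot20+8\cdot18=345.$$

In every case $d\le346$. ∎

## 4. Proofs of Theorems A and B

We work in the closed Klein ball $\overline{\mathbb H}{}^n$, centred at $o$. Let $\bar P$ be the closure of $P$, and put $F_a=\bar P\cap a^\perp$. These sets are compact and convex. Write $W_I$ for the subgroup generated by the reflections $r_a$ with $a\in I$. It is finite exactly when $I$ is elliptic.

The next lemma is standard [20]. We include its short proof.

**Lemma 6.** *For finite $I\subset V$, the set $\bigcap_{a\in I}F_a$ meets $\mathbb H^n$ if $I$ is elliptic. It is a single ideal point if $I$ is singular, and it is empty if $I$ is indefinite.*

*Proof.* Let $I$ be elliptic. The inverse of its Gram matrix has nonnegative entries. So the projection of $o$ to $I^\perp$ has the form $o-\sum_{a\in I}t_a a$ with all $t_a\ge0$. This vector is future timelike and has positive product with every node outside $I$.

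Let $I$ be singular, with $z$ as in Lemma 1. Then $-z$ is future null, orthogonal to $I$, and has nonnegative product with every node. It represents the only point of the closed ball orthogonal to $z$.

Finally, a set orthogonal to a nonzero timelike or null vector is semidefinite. ∎

Call the ideal points arising from singular sets the *cusps* of $P$. If $I$ is singular, then $W_I$ is an infinite group fixing a null vector, and so it contains a parabolic element. Hence a convex cocompact group has no singular sets.

For the rest of this section $V$ is finite, and $D$ is as in Theorem 2. We prove that $\operatorname{vcd}W\le\max(D,r)$ and $\dim\Lambda(W)\le D-1$. This gives all the upper bounds in Theorems A and B. The bound $7$ is attained by the right-angled group of finite covolume in $\mathbb H^8$ from [17], whose limit set is $S^7$.

### 4.1. Cohomological dimension

By Davis's formula [7, Corollary 8.5.5], $\operatorname{vcd}W$ is the largest $k$ such that $\tilde H^{k-1}(L_{V\setminus I})\ne0$ for some elliptic $I$.

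Let $A\subset V$. By Lemma 1(c), each singular subset of $A$ lies in a unique maximal singular subset $J$ of $A$. So $K_A$ is obtained from $L_A$ by attaching the full simplex on each such $J$ along $L_J$. Therefore
$$H^{k+1}(K_A,L_A)\cong\bigoplus_J\tilde H^k(L_J).$$

The complex $L_J$ is a join, with a simplex for each finite component of $J$ and the boundary of a simplex for each affine component. It is thus contractible or a sphere $S^{\rho-1}$. In the second case $W_J$ contains $\mathbb Z^\rho$, so $\rho\le r$.

Theorem 2 and the sequence of the pair now give $\tilde H^k(L_A)=0$ for $k\ge\max(D,r)$. Hence $\operatorname{vcd}W\le\max(D,r)$.

### 4.2. Cohomology of the limit set

Write $\Lambda=\Lambda(W)$. We may assume that $W$ is infinite. We use Čech cohomology, and first show that
$$\check H^k(\Lambda)=0\qquad(k\ge D).\tag{2}$$

For $p\in\bar P$ put $I(p)=\{a\in V:p\in F_a\}$. If $I(p)$ is singular, then $p$ is one of the finitely many cusps. If $I(p)$ is elliptic, then the finitely many chambers $u\bar P$ with $u\in W_{I(p)}$ cover a neighbourhood of $p$ in the closed ball. In that case $p\notin\Lambda$, and no other closed chamber contains $p$. In particular:

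$(**)$ *Only countably many points of $\Lambda$ lie in closed chambers.*

List the elements of $W$ as $w_1,w_2,\dots$ in order of nondecreasing word length $\ell$. A convex subset of the unit ball with Euclidean diameter at least $\varepsilon$ contains a point of norm at most $\sqrt{1-\varepsilon^2/4}$, provided it is closed. The tiling is locally finite in $\mathbb H^n$, so the diameters of the chambers $w_i\bar P$ tend to zero. It follows that the sets
$$X_m=\Lambda\cup\bigcup_{i>m}w_i\bar P$$
are compact, with $X_0=\overline{\mathbb H}{}^n$ and $\bigcap_mX_m=\Lambda$.

Fix $m\geq1$ and put
$$w=w_m,\qquad A=\{a\in V:\ell(wr_a)>\ell(w)\},\qquad F^A=\bigcup_{a\in A}F_a.$$
The set $V\setminus A$ is elliptic, and $w$ is the unique longest element of $wW_{V\setminus A}$ [7, §4.7].

Let $p\in\bar P$. If $p\in F^A$, then $wp$ lies in a later chamber. If $p\notin F^A$, then $I(p)\subset V\setminus A$, so $wp$ lies neither in $\Lambda$ nor in a later chamber. Thus
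$$X_{m-1}\setminus X_m=w(\bar P\setminus F^A).$$

By Lemma 6, the cover of $F^A$ by the convex sets $F_a$ has nerve $K_A$. Excision and the nerve theorem give, for $k\ge D$,
$$\check H^{k+1}(X_{m-1},X_m)\cong\check H^{k+1}(\bar P,F^A)\cong\tilde H^k(K_A)=0.$$
So $\check H^k(X_{m-1})\to\check H^k(X_m)$ is onto. By induction $\check H^k(X_m)=0$ for every $m$. Continuity of Čech cohomology gives (2).

### 4.3. Dimension of the limit set

Alexandroff's theorem [9] says that the dimension of a finite-dimensional compact metric space is the largest $e$ such that $H_c^e(O)\ne0$ for some open subset $O$. Let $e=\dim\Lambda$, and suppose that $e\ge D$.

Call the part of $\Lambda$ strictly on one side of a mirror of $W$ a *cap*. If $C$ is a cap, then folding along its mirror retracts $\Lambda$ onto $\Lambda\setminus C$. Hence $H_c^e(C)=\check H^e(\Lambda,\Lambda\setminus C)$ injects into $\check H^e(\Lambda)$, which is zero by (2).

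The groups $H_c^{e+1}$ vanish on all open subsets of $\Lambda$. So the Mayer–Vietoris sequence and a direct limit show that $H_c^e$ vanishes on every union of caps.

Let $O\subset\Lambda$ be open, and let $O'$ be the union of the caps contained in $O$. If $\xi\in O$ lies in no closed chamber, then the ray from $o$ to $\xi$ crosses infinitely many mirrors. By local finiteness, $\xi$ lies in caps of arbitrarily small diameter, so $\xi\in O'$.

By $(**)$, the locally compact space $O\setminus O'$ is therefore countable. Since $e\ge1$, we have $H_c^e(O\setminus O')=0$. The exact sequence
$$H^e_c(O')\to H^e_c(O)\to H^e_c(O\setminus O')$$
gives $H_c^e(O)=0$. As $O$ was arbitrary, this contradicts Alexandroff's theorem. Hence $\dim\Lambda\le D-1$, and Theorems A and B are proved. ∎

## 5. Proof of Theorem C

Now $V$ may be infinite. By Theorem 2, universal coefficients and a direct limit, $\tilde H_k(K)=0$ for $k\ge346$.

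We have $\Gamma=W\rtimes\Gamma_P$, where $\Gamma_P$ is the stabilizer of $P$. Choose a $\Gamma$-invariant family of small, pairwise disjoint closed horoballs $B_\xi$, centred at the parabolic fixed points $\xi$ of $\Gamma$.

A reflection whose mirror meets $B_\xi$ must preserve $B_\xi$, so its mirror passes through $\xi$. Thus, if $P$ meets $B_\xi$, then $\xi\in\bar P$, and $P\cap B_\xi$ is the product of a ray and a Euclidean convex polyhedron. Its walls are given by the nodes of $V_\xi=V\cap\xi^\perp$.

Let $Q$ be $P$ with the interiors of the horoballs removed. Retracting along the rays shows that $Q$ is contractible. It is an $n$-manifold with boundary on which $\Gamma_P$ acts properly and cocompactly. The same retraction shows that $\partial Q$ is homotopy equivalent to
$$\partial P\cup\bigcup_\xi(P\cap B_\xi).$$
(In this section $\partial$ denotes the topological boundary.) This space has a locally finite cover by closed convex sets, namely the facets of $P$ and the nonempty sets $P\cap B_\xi$. By Lemma 6, the nerve of this cover is $L$ with a cone attached over each $L_{V_\xi}$.

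Enlarge each cone to the full simplex on $V_\xi\cup\{\xi\}$. This preserves the homotopy type, because the cone and the simplex are both contractible, and each singular set lies in only one $V_\xi$.

Every cusp of $P$ is a parabolic fixed point. So the resulting complex is $K$ with cones attached over simplices, together with an isolated point for each empty $V_\xi$. Hence $\tilde H_k(\partial Q)=0$ for $k\ge346$.

By Selberg's lemma, $\Gamma_P$ has a torsion-free subgroup $E$ of finite index. Let $c$ be its cohomological dimension. By [3, Chapter VIII, §§6–8] and Lefschetz duality,
$$0\ne H^c(E;\mathbb ZE)\cong H_c^{\,c}(Q)\cong H_{n-c}(Q,\partial Q)\cong\tilde H_{n-c-1}(\partial Q).$$
So $n-c-1\le345$, that is, $\operatorname{vcd}(\Gamma/W)=c\ge n-346$. ∎

## 6. Proof of Theorem D

Let $V$ be the Coxeter generating set, and give $\mathbb R^V$ the bilinear form $G$. There are no singular sets, so $K=L$. Facts (C1) and (C2) and Lemmas 3 and 5 do not depend on the signature. By Davis's formula, it suffices to bound $d$ when $\tilde H^{d-1}(K_A)\ne0$.

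Choose a linear map $s:\mathbb R^V\to\mathbb R^q$ such that $G$ is positive semidefinite on $\ker s$. Put $\varepsilon=1/200$. Choose an integer $j>q$ with
$$(1+\varepsilon^2)^{j-q}\ge j^q,\qquad j=O(q\log(q+1)).$$
We may assume $d>j$. Start from the state $(\emptyset,A)$.

**Step 1.** While some $s(b)$ with $b\in B$ lies outside the span of $s(T)$, test a node for which $s(b)$ is farthest from that span. This ends with $T=\{a_1,\dots,a_p\}$, where $p\le q$, and with $s(B)$ contained in $E=\operatorname{span}s(T)$.

Let $\delta_i$ be the distance from $s(a_i)$ to the span of its predecessors. In the Gram–Schmidt basis of $E$, the $i$-th coordinate of every vector in $s(T\cup B)$ has absolute value at most $\delta_i$.

**Step 2.** On $E$, put
$$Q_T=\sum_{a\in T}s(a)s(a)^{\mathsf T},\qquad\lambda_T(b)=s(b)^{\mathsf T}Q_T^{-1}s(b).$$
Repeatedly test a node maximizing $\lambda_T$, until $|T|=j$.

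Accepting $b$ multiplies $\det Q_T$ by $1+\lambda_T(b)$, and the values of $\lambda_T$ do not increase as $T$ grows. The determinant starts at $\prod\delta_i^2$. By Hadamard's inequality, it ends at no more than $j^p\prod\delta_i^2$. So every remaining $b$ satisfies $(1+\lambda_T(b))^{j-p}\le j^p$, and hence $\lambda_T(b)\le\varepsilon^2$.

Taking $t_a=s(a)^{\mathsf T}Q_T^{-1}s(b)$, we get
$$s(b)=\sum_{a\in T}t_a\,s(a),\qquad\sum_{a\in T}t_a^2=\lambda_T(b)\le\varepsilon^2.\tag{3}$$
Finally, discard every $b$ for which $T+b$ is indefinite.

**Step 3.** Suppose $c\in B$ has five neighbours $b_1,\dots,b_5\in B$. Then $z=7c+3\sum b_i$ has coefficient sum $22$, and $G(z,z)\le49+45-105=-11$. By (3), there is $t\in\mathbb R^T$ with $s(t)=s(z)$ and Euclidean norm $|t|\le22\varepsilon$.

An elliptic Gram matrix is the identity minus a nonnegative matrix of spectral radius less than $1$. Hence $G(t,t)\le2|t|^2$. By Cauchy–Schwarz in the elliptic set $T+b$, we have $|G(b,t)|\le\sqrt2\,|t|$ for each $b\in B$. Therefore
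$$0\le G(z-t,z-t)\le-11+2\sqrt2\cdot22^2\varepsilon+2\cdot22^2\varepsilon^2<0,$$
a contradiction. So each node of $B$ has at most $4+3=7$ neighbours in $T\cup B$.

**Step 4.** Take a maximal family of pairwise disjoint, mutually orthogonal, minimal indefinite subsets of $T\cup B$. It has at most $q$ members, so its union $H$ has at most $10q$ nodes. By maximality, $H$ satisfies the hypothesis of Lemma 5. The resulting set $S$ has $|S\cap\partial H|\le70q$. Hence
$$d\le j+10q+19\cdot70q=O(q\log(q+1)).\qquad∎$$

## 7. What remains open

The largest dimension of the limit set of a finitely generated reflection group lies between $20$, by Borcherds's example, and $345$. For right-angled convex cocompact groups it is $3$ or $4$, with $3$ attained by the right-angled $120$-cell and by the groups of [8]. The exact maximal dimensions of compact and of finite-volume Coxeter polytopes also remain unknown.

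## References

1. S. Alexandrov, *Lannér diagrams and combinatorial properties of compact hyperbolic Coxeter polytopes*, arXiv:2203.07248.
2. R. Borcherds, *Automorphism groups of Lorentzian lattices*, J. Algebra 111 (1987).
3. K. S. Brown, *Cohomology of Groups*, Springer, 1982.
4. V. O. Bugaenko, *Arithmetic crystallographic groups generated by reflections, and reflective hyperbolic lattices*, Adv. Soviet Math. 8 (1992).
5. A. Burcroff, *Near classification of compact hyperbolic Coxeter $d$-polytopes with $d+4$ facets and related dimension bounds*, arXiv:2201.03437.
6. J. Danciger, F. Guéritaud, F. Kassel, *Convex cocompactness in pseudo-Riemannian hyperbolic spaces*, Geom. Dedicata 192 (2018).
7. M. W. Davis, *The Geometry and Topology of Coxeter Groups*, Princeton University Press, 2008.
8. S. Douba, G.-S. Lee, L. Marquis, L. Ruffoni, *Convex cocompact groups with three-dimensional limit sets*, arXiv:2604.00466.
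9. A. N. Dranishnikov, *Cohomological dimension theory of compact metric spaces*, Topology Atlas Invited Contributions 6 (2001).
10. G. Dufour, *Notes on right-angled Coxeter polyhedra in hyperbolic spaces*, Geom. Dedicata 147 (2010).
11. L. Guo, F. Zheng, *Dimension bounds for finite-volume hyperbolic Coxeter polytopes*, arXiv:2611.01795.
12. J. E. Humphreys, *Reflection Groups and Coxeter Groups*, Cambridge University Press, 1990.
13. T. Januszkiewicz, J. Świątkowski, *Hyperbolic Coxeter groups of large dimension*, Comment. Math. Helv. 78 (2003).
14. A. Kolpakov, *Sharp dimension bounds for right-angled hyperbolic polytopes*, arXiv:2610.38900.
15. A. Kolpakov, *Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes*, arXiv:2611.31913.
16. V. V. Nikulin, *On arithmetic groups generated by reflections in Lobachevsky spaces*, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).
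17. L. Potyagailo, E. Vinberg, *On right-angled reflection groups in hyperbolic spaces*, Comment. Math. Helv. 80 (2005).
18. M. N. Prokhorov, *The absence of discrete reflection groups with noncompact fundamental polyhedron of finite volume in Lobachevsky space of large dimension*, Izv. Akad. Nauk SSSR Ser. Mat. 50 (1986).
19. E. B. Vinberg, *The absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension*, Trudy Moskov. Mat. Obshch. 47 (1984).
20. E. B. Vinberg, *Hyperbolic reflection groups*, Russian Math. Surveys 40 (1985).
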